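# A polynomial-time median for symmetric functional data: Computation, robustness and optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Medians built from one-dimensional projections resist contamination in any dimension, but they are hard to compute. We show that almost all of this robustness can be obtained in polynomial time, for every centrally symmetric distribution and without moment assumptions. Suppose that a fraction $\varepsilon$ of the data is corrupted, and let $\sigma$ be the largest median absolute deviation of a projection. For each fixed $k$ we construct a polynomial-time estimator of the center with error $O(\sigma\varepsilon^{1-1/(2k)})$. In quasi-polynomial time the error is $O(\sigma\varepsilon\sqrt{\log(1/\varepsilon)})$. The results extend to Hilbert spaces, where an effective dimension replaces the ambient one. Earlier guarantees of this order required elliptical symmetry, independent coordinates, or conditions on higher moments. A lower bound for statistical query algorithms shows that our trade-off between the exponent of $\varepsilon$ and the running time is of the right order.

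## 1. Introduction: Robust centers of symmetric distributions

One of the main uses of statistical depth is to define a median for multivariate and functional data. The halfspace median (Tukey, 1975) and the projection median (Stahel, 1981; Donoho, 1982; Zuo, 2003) look for a point that is central in every one-dimensional projection. Under symmetry and mild regularity, a fraction $\varepsilon$ of outliers moves them by $O(\varepsilon)$ units of scale, whatever the dimension (Adrover and Yohai, 2002; Chen et al., 2018; Zhu et al., 2020). The spatial median is much easier to compute, but its bias in $\mathbb R^d$ can be of order $\varepsilon\sqrt d$ (Lai et al., 2016).

Regularized versions of these depths are now available in a separable Hilbert space $\mathbb H$ (Yeon et al., 2025; Bočinec et al., 2026a). Bočinec et al. (2026b) study the regularized projection depth in practice and establish a high breakdown point for its median. They identify approximate computation by random directions as the main drawback of the depth. This difficulty is not specific to their algorithm. The projection depth is NP-hard to compute (Bernholt, 2006), and random approximations of the halfspace depth can require exponentially many directions (Briend et al., 2025).

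It is therefore natural to ask whether *any* efficiently computable estimator has the robustness of a projection-type median on general symmetric data. We work in the following model.

**Definition (Symmetric model).** A distribution $P$ of $X\in\mathbb H$ is *centrally symmetric* about $\mu$ if $X-\mu\overset{d}{=}\mu-X$. Its *scale* and *radius* are
$$\sigma(P)=\sup_{\|v\|=1}\mathsf{MAD}[\langle X,v\rangle],\qquad \rho(P)=\mathsf{med}[\|X-\mu\|].$$
An *$\varepsilon$-corrupted sample* from $P$ arises from a random sample $X_1^\circ,\dots,X_n^\circ$ by replacing at most $\varepsilon n$ points. The replacement may depend on the whole sample.

Both $\sigma(P)$ and $\rho(P)$ are always finite. The ratio $(\rho(P)/\sigma(P))^2$ is an effective dimension that needs no moments.

Polynomial-time estimators with dimension-free error were first obtained for Gaussian data (Diakonikolas et al., 2019; see also Lai et al., 2016). Beyond that case, the following is known.

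- With bounded covariance, the error is $O(\sqrt\varepsilon)$ (Steinhardt et al., 2018).
- If the moments of order $2k$ have sum-of-squares bounds, the error is $O(\varepsilon^{1-1/(2k)})$ (Hopkins and Li, 2018; Kothari et al., 2018). All sub-Gaussian distributions have such bounds (Diakonikolas et al., 2025).
- With bounded moments alone, there is evidence that improving on $\sqrt\varepsilon$ is intractable (Hopkins and Li, 2019).
- Closest to our work, Novikov et al. (2023) dispense with moments for two symmetric families. They obtain $O(\varepsilon\sqrt{\log(1/\varepsilon)})$ for products of symmetric distributions and for elliptical distributions with known scatter. For elliptical distributions with unknown scatter they obtain $O(\varepsilon^{1-1/(2k)})$.

We know of no earlier polynomial-time estimator with error $o(\sqrt\varepsilon)$ for all centrally symmetric distributions, even among those with bounded covariance.

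Our main result is that symmetry alone suffices. For every centrally symmetric $P$ on $\mathbb R^d$, an estimator $\widehat\mu$ with time and sample size $(d/\varepsilon)^{O(k)}$ satisfies
$$\|\widehat\mu-\mu\|\le C\sqrt k\,\sigma(P)\,\varepsilon^{1-1/(2k)},\tag{1}$$
where $C$ is an absolute constant. For functional data, the effective dimension takes the place of $d$.

The estimator is a multivariate version of the iterated Winsorization of Huber (1964). Like Novikov et al. (2023), we apply an odd score function to the residuals. Their scores clip coordinates or norms, and so rely on the structure of the two families. We *learn* the score, by projecting the residuals onto a convex set of configurations with certifiably sub-Gaussian moments. Such a projection would distort the mean of a general distribution, but an odd map preserves a center of symmetry. The main step, Lemma 3, shows that the projection also remains sensitive to a shift in every direction.

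Section 2 constructs the estimator. Section 3 establishes (1) for multivariate and for functional data, and Section 4 gives the lower bound. All proofs are collected in Section S.1.

### Notations

We write $\operatorname{ave}a_i=n^{-1}\sum_{i=1}^na_i$ and $\operatorname{clip}(t)=\max\{-1,\min\{1,t\}\}$. The symbol $\preceq$ is the positive semidefinite order, $\|\cdot\|_F$ is the Frobenius norm, and $\partial_u$ is the derivative in direction $u$. The letter $C$ denotes absolute constants that may change from line to line. Unless stated otherwise, $d\ge2$ and $k\ge2$ are integers. We fix
$$K=10^4,\qquad \Lambda=10^8,\qquad G\sim N(0,\Lambda I_d).$$
No constant has been optimized.

## 2. Construction of the median

The score is a composition of two odd maps. The first gives the residuals bounded second moments, and the second gives them bounded moments up to order $2k$.

### 2.1. Bounding the second moments

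Let $\mathcal M$ be the set of positive semidefinite $d\times d$ matrices of trace one. For $M\in\mathcal M$, let $\pi_M$ be the nearest-point projection onto the ellipsoid
$$E_M=\{z\in\mathbb R^d: z^\top(M+I/d)z\le K\}.$$
Given $Y_1,\dots,Y_n\in\mathbb R^d$, put $M_1=I/d$. For $t=1,\dots,d^2$, let
$$S_t=\operatorname{ave}\pi_{M_t}(Y_i)\pi_{M_t}(Y_i)^\top,$$
and let $M_{t+1}$ be the point of $\mathcal M$ nearest to $M_t+S_t/(Kd^2)$ in the Frobenius norm. This is the online gradient method of Zinkevich (2003). Define
$$\pi=d^{-2}\sum_{t=1}^{d^2}\pi_{M_t}.\tag{2}$$

**Lemma 1.** *The map $\pi$ is odd and $1$-Lipschitz, and the following hold.*

*(i) $\operatorname{ave}\pi(Y_i)\pi(Y_i)^\top\preceq2KI$.*

*(ii) Let $Y_i=Z_i+\Delta$ with $\|\Delta\|\le1/2$. Suppose that for each unit vector $v$, at least $n/3$ indices satisfy $|\langle Z_i,v\rangle|\le1$. Then, for any choice of the matrices $M_t\in\mathcal M$ in (2),*
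$$\Big\|\Delta-\tfrac12\operatorname{ave}\big[\pi(Y_i)-\pi(Y_i-2\Delta)\big]\Big\|\le\tfrac{\sqrt3}{2}\|\Delta\|.$$

The proof of (ii) passes from directions to quadratic forms by Gaussian rounding, as in Depersin and Lecué (2022).

### 2.2. Bounding the higher moments

Call a symmetric tensor $T$ of order $2j$ *positive* if the $d^j\times d^j$ matrix obtained by splitting its indices into two halves is positive semidefinite. For $j=0$ this means a non-negative number. Let $\Phi_k$ be the convex cone of polynomials
$$\varphi(z)=\sum_{j=0}^k\langle T_j,z^{\otimes2j}\rangle,\qquad T_0,\dots,T_k\text{ positive}.$$
In each degree, this is the cone dual to the sums of squares (Reznick, 1992).

**Lemma 2.**

*(i) The cone $\Phi_k$ contains $\langle v,\cdot\rangle^{2j}$ for all $v$ and $j\le k$. It is closed under linear substitutions $\varphi\mapsto\varphi(N\,\cdot)$ and under $\varphi\mapsto\partial_u^2\varphi$.*

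*(ii) Each $\varphi\in\Phi_k$ is even and convex, and its homogeneous components are non-negative.*

*(iii) If $\varphi\in\Phi_k$ and $\|a\|\le\sqrt\Lambda$, then $\varphi(a)\le\mathbb E\varphi(G)$.*

Consider the closed convex set of configurations
$$\mathcal C_k=\big\{(z_1,\dots,z_n)\in(\mathbb R^d)^n:\ \operatorname{ave}\varphi(z_i)\le\mathbb E\varphi(G)\text{ for all }\varphi\in\Phi_k\big\}.$$
This is a form of the certifiable sub-Gaussianity of Kothari et al. (2018). Projection onto $\mathcal C_k$ is a semidefinite analogue of projection in the convex order (Alfonsi et al., 2020; Gozlan and Juillet, 2020). Since $(2k-1)!!\le k^k$, every element of $\mathcal C_k$ satisfies
$$\operatorname{ave}\langle u,z_i\rangle^{2k}\le(k\Lambda)^k\quad\text{for all unit vectors }u.\tag{3}$$

For $\varphi\in\Phi_k$, let $\psi_\varphi=(\mathrm{id}+\nabla\varphi)^{-1}$ be the proximal map of $\varphi$. By Lemma 2(ii), it is defined on all of $\mathbb R^d$, odd and $1$-Lipschitz.

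**Lemma 3.** *Suppose that $\operatorname{ave}U_iU_i^\top\preceq4KI$. Let $(z_1,\dots,z_n)$ be the Euclidean projection of $(U_1,\dots,U_n)$ onto $\mathcal C_k$. Then there is $\varphi\in\Phi_k$ with $z_i=\psi_\varphi(U_i)$ for all $i$. Moreover, whenever $\max_i\|U_i-U_i'\|\le a\le2/k$,*
$$\big\|\operatorname{ave}\big[\psi_\varphi(U_i)-\psi_\varphi(U_i')\big]-\operatorname{ave}[U_i-U_i']\big\|\le0.03\,a.$$

The projection may move every data point by a large amount. Lemma 3 says that it nevertheless transmits small perturbations almost unchanged on average.

### 2.3. The algorithm

**Definition (Moment-projection median).** Let $X_1,\dots,X_n\in\mathbb R^d$. A *step* from $\theta\in\mathbb R^d$ at scale $s>0$ is as follows.

1. Put $Y_i=(X_i-\theta)/s$, construct $\pi$ as in (2), and let $U_i=\pi(Y_i)$.
2. Project $(U_1,\dots,U_n)$ onto $\mathcal C_k$ to obtain $(z_1,\dots,z_n)$.
3. Move to $\theta^+=\theta+s\operatorname{ave}z_i$.

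Given $\sigma>0$, start at the coordinatewise median $\theta_0$. Obtain $\theta_{j+1}$ by a step from $\theta_j$ at scale
$$s_j=\sigma\max\{1,\ k\sqrt d\,(0.95)^j\}.$$
The *moment-projection median* is $\widehat\mu=\theta_J$, where $J=\lceil20\log(k\sqrt d)\rceil+\lceil10\log n\rceil$.

The algorithm does not use $\varepsilon$. To analyze it, let $\mathcal F$ be the class of all functions
$$x\mapsto\operatorname{clip}\Big(\tau^{-1}\big\langle u,\psi_\varphi\big(\pi((x-\theta)/s)\big)\big\rangle\Big).$$
Here $\|u\|=1$, $s,\tau>0$, $\theta\in\mathbb R^d$, $\varphi\in\Phi_k$, and $\pi$ has the form (2) with arbitrary $M_t\in\mathcal M$. We need two deterministic conditions on the data.

- **(A)** For each unit vector $v$, at least $n/3$ points satisfy $|\langle X_i-\mu,v\rangle|\le\sigma$.
- **(B)** For each $F\in\mathcal F$, $|\operatorname{ave}F(X_i)-\operatorname{ave}F(2\mu-X_i)|\le5\varepsilon$.

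**Lemma 4.** *Assume (A) and (B). If $s\ge\sigma$ and $\|\theta-\mu\|\le s/k$, then*
$$\|\theta^+-\mu\|\le0.9\,\|\theta-\mu\|+7\sqrt{k\Lambda}\,\varepsilon^{1-1/(2k)}s.$$

## 3. Robustness of the median

### 3.1. Multivariate data

**Theorem 5.** *There are absolute constants $C,\varepsilon_0>0$ with the following property. Let $P$ be any distribution on $\mathbb R^d$ that is centrally symmetric about $\mu$, and let $\sigma>0$ satisfy $\sigma\ge\sigma(P)$. Let $0<\varepsilon\le\varepsilon_0$, $2\le k\le2\log(1/\varepsilon)$, $\delta\in(0,1)$, and*
$$n\ge C\varepsilon^{-2}\big(d^{Ck}+\log(1/\delta)\big).$$
*With probability at least $1-\delta$, every $\varepsilon$-corruption of a random sample of size $n$ from $P$ gives*
$$\|\widehat\mu-\mu\|\le C\sqrt k\,\sigma\,\varepsilon^{1-1/(2k)}.$$
*An estimate satisfying this bound is computable in time polynomial in $n$, $d^k$ and the bit length of the input.*

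For any fixed $\eta>0$, the error $O(\sigma\varepsilon^{1-\eta})$ is thus attained in polynomial time. The choice $k=\lfloor\log(1/\varepsilon)\rfloor$ gives the error $O(\sigma\varepsilon\sqrt{\log(1/\varepsilon)})$ with time and sample size $d^{O(\log(1/\varepsilon))}$.

Each step moves the estimate by at most $s_j\sqrt\Lambda$, because $\operatorname{ave}\langle u,z_i\rangle^2\le\Lambda$ on $\mathcal C_k$ for unit $u$. Hence $\widehat\mu$ stays within a data-independent distance of the coordinatewise median. For fixed $\sigma$ it therefore has the same breakdown point, $\lfloor(n+1)/2\rfloor/n$, in the usual norm sense.

Theorem 5 does not contain the result of Novikov et al. (2023) on product distributions. For example, independent standard Cauchy coordinates have $\sigma(P)=\sqrt d$.

### 3.2. Functional data

In infinite dimension we use some of the curves to select a subspace. The contamination is now a total variation neighborhood of $P$. It includes the mixtures $(1-\varepsilon)P+\varepsilon Q'$ considered by Bočinec et al. (2026b).

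**Theorem 6.** *There are absolute constants $C,\varepsilon_0>0$ with the following property. Let $P$ be centrally symmetric about $\mu$ in a separable Hilbert space $\mathbb H$. Let $\sigma>0$, $\sigma\ge\sigma(P)$ and $\rho\ge\max\{\sigma,\rho(P)\}$. Let $X_1,\dots,X_n$ be a random sample from a distribution within total variation distance $\varepsilon\in(0,\varepsilon_0]$ of $P$. Assume*
$$2\le k\le\log(1/\varepsilon),\qquad n\ge\big(\rho/(\sigma\varepsilon)\big)^{Ck}.$$
*Put $m=\lceil10^8\rho^2/(\sigma\varepsilon)^2\rceil$. Let $\widehat\mu$ be the moment-projection median of the orthogonal projections of $X_{m+1},\dots,X_n$ onto $\operatorname{span}(X_1,\dots,X_m)$. With probability at least $0.99$,*
$$\|\widehat\mu-\mu\|\le C\sqrt k\,\sigma\,\varepsilon^{1-1/(2k)}.$$
*Given the inner products $\langle X_i,X_j\rangle$, the running time is polynomial in $n$ and the bit length of the input.*

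The effective dimension affects the sample size and the running time, but not the error. In the two-sample shift problem, even symmetry is unnecessary.

**Corollary 7.** *Let $W,W'$ be independent with the same arbitrary distribution on $\mathbb H$, and let $P_0$ be the law of $W-W'$. Take two independent random samples of size $n$, from distributions within total variation distance $\varepsilon/2$ of the laws of $W+\mu$ and $W$, respectively. Then Theorem 6, with $\sigma(P_0)$ and $\rho(P_0)$ in place of $\sigma(P)$ and $\rho(P)$, applies to the paired differences and estimates $\mu$.*

## 4. The price of polynomial time

We now show that the loss in the exponent of $\varepsilon$ is unavoidable for a broad class of algorithms. A *statistical query* of tolerance $\tau$ to a distribution $Q$ is a measurable function $f:\mathbb R^d\to[-1,1]$. A valid answer is any number within $\tau$ of $\int f\,dQ$. Queries may be chosen adaptively and at random. A tolerance $\tau$ corresponds to a sample of size about $\tau^{-2}$.

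**Theorem 8.** *For each integer $k\ge1$ there is $c_k>0$ with the following property. Let $\varepsilon\in(0,1/2)$, and let $d$ be sufficiently large in terms of $k$ and $\varepsilon$. Consider any algorithm making at most $d^{k/3}$ statistical queries of tolerance $d^{-k/3}$. Then there exist*

- *a distribution $P$ on $\mathbb R^d$, centrally symmetric about some $\mu$, with $\sigma(P)\le2$,*
- *a contaminated distribution $Q=(1-\eta)P+\eta Q'$ with $\eta\le\varepsilon$, and*
- *valid answers to the queries to $Q$,*

*such that the algorithm's estimate of $\mu$ has error at least $c_k\varepsilon^{1-1/(2k)}$ with probability at least $1/3$.*

The proof uses the moment-matching method of Diakonikolas et al. (2017). The same exponent appears, without the symmetry requirement, in Diakonikolas et al. (2022). Together, Theorems 5 and 8 show that the exponent $1-1/(2k)$ corresponds to resources $d^{\Theta(k)}$. The lower bound is specific to the statistical query model.

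Our results concern polynomial-time feasibility. The constants are far too large for direct use, and the estimator does not evaluate the projection depth itself. It remains open whether central symmetry can be relaxed to halfspace symmetry.

## S.1. Proofs of theoretical results

**Proof of Lemma 1.** The projection onto a symmetric closed convex set is odd and satisfies
$$\|\pi_M(y)-\pi_M(y')\|^2\le\langle\pi_M(y)-\pi_M(y'),y-y'\rangle.\tag{S.1}$$
Hence $\pi$ is odd and $1$-Lipschitz.

(i) By the definition of $E_{M_t}$, we have $\langle S_t,M_t\rangle\le K$ and $\|S_t\|_F\le\operatorname{tr}S_t\le Kd$. Put $h=1/(Kd^2)$ and fix $M\in\mathcal M$. The projection onto $\mathcal M$ is $1$-Lipschitz, so
$$\|M_{t+1}-M\|_F^2\le\|M_t-M\|_F^2+2h\langle S_t,M_t-M\rangle+h^2K^2d^2.$$
Summing over $t$ and using $\|M_1-M\|_F\le1$ gives
$$\sum_{t=1}^{d^2}\langle S_t,M-M_t\rangle\le\frac1{2h}+\frac{hK^2d^4}{2}=Kd^2.\tag{S.2}$$
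Take $M=uu^\top$ with $\|u\|=1$. By Jensen's inequality,
$$\operatorname{ave}\langle u,\pi(Y_i)\rangle^2\le d^{-2}\sum_tu^\top S_tu\le2K.$$

(ii) Fix $M\in\mathcal M$. Let $A=M+I/d$ and $g\sim N(0,A)$. Since $\mathbb E\|g\|^2=2$, we have $\mathbb P(\|g\|\le5)\ge23/25$. The assumption on the $Z_i$ then gives
$$\operatorname{ave}\mathbb P(|\langle Z_i,g\rangle|\le5)\ge\tfrac13\cdot\tfrac{23}{25}>0.3.$$
If $Z_i^\top AZ_i>80^2$, the $i$th probability is at most $10/(80\sqrt{2\pi})<0.05$. Thus at least $n/4$ indices satisfy $Z_i^\top AZ_i\le80^2$. Because $\Delta^\top A\Delta\le1$, for these indices both $Y_i=Z_i+\Delta$ and $Y_i-2\Delta=Z_i-\Delta$ lie in $E_M$.

Let $b=\frac12\operatorname{ave}[\pi(Y_i)-\pi(Y_i-2\Delta)]$. By (S.1), each term $\langle\pi_{M_t}(Y_i)-\pi_{M_t}(Y_i-2\Delta),2\Delta\rangle$ is non-negative. For each $t$, at least $n/4$ of these terms equal $4\|\Delta\|^2$. Hence $\langle b,\Delta\rangle\ge\|\Delta\|^2/4$. Jensen's inequality and (S.1) also give $\|b\|^2\le\langle b,\Delta\rangle$. Therefore
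$$\|\Delta-b\|^2\le\|\Delta\|^2-\langle b,\Delta\rangle\le\tfrac34\|\Delta\|^2.\qquad\square$$

**Proof of Lemma 2.** The tensor $v^{\otimes2j}$ is positive. A linear substitution $N$ replaces the matrix of $T_j$ by its congruence with $N^{\otimes j}$, which preserves positivity. Next,
$$\partial_u^2\langle T_j,z^{\otimes2j}\rangle=2j(2j-1)\langle T',z^{\otimes(2j-2)}\rangle,$$
where $T'$ arises from $T_j$ by contracting one index in each half with $u$. This tensor is symmetric and positive, which proves (i).

Each homogeneous component $\varphi_j(z)=\langle T_j,z^{\otimes2j}\rangle$ is a positive semidefinite quadratic form evaluated at $z^{\otimes j}$. So it is non-negative. Applied to $\partial_u^2\varphi\in\Phi_k$, this also gives convexity, and (ii) follows.

For (iii), write $a=\|a\|e$ with $\|e\|=1$. Conditioning on $\langle G,e\rangle$ and using Jensen's inequality,
$$\mathbb E\varphi(G)\ge\mathbb E\varphi(\langle G,e\rangle e)=\sum_j(2j-1)!!\,\Lambda^j\varphi_j(e)\ge\sum_j\|a\|^{2j}\varphi_j(e)=\varphi(a).\qquad\square$$

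**Proof of Lemma 3.** *Step 1: The projection is a proximal map.* By Wick's formula,
$$\mathbb E\varphi(G)=\sum_j(2j-1)!!\,\Lambda^j\operatorname{tr}T_j,$$
where the trace is that of the $d^j\times d^j$ matrix of $T_j$. Hence
$$\mathcal B=\{\varphi\in\Phi_k:\varphi(0)=0,\ \mathbb E\varphi(G)=1\}$$
is compact and convex. The function $\Gamma(z)=\max_{\varphi\in\mathcal B}\operatorname{ave}\varphi(z_i)$ is finite and convex. We have $\mathcal C_k=\{\Gamma\le1\}$ and $\Gamma(0)=0$.

The projection $z$ minimizes $\frac12\operatorname{ave}\|z_i-U_i\|^2$ subject to $\Gamma\le1$. Slater's condition holds, so there is a Lagrange multiplier $\lambda\ge0$ with $\lambda(\Gamma(z)-1)=0$. The maximizers in the definition of $\Gamma(z)$ form a compact convex set, and $\operatorname{ave}\varphi(z_i)$ is linear in $\varphi$. By Danskin's theorem, each subgradient of $\Gamma$ at $z$ is therefore the gradient of $z\mapsto\operatorname{ave}\varphi_0(z_i)$ for a single maximizer $\varphi_0$. With $\varphi=\lambda\varphi_0$, the optimality conditions become
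$$U_i=z_i+\nabla\varphi(z_i)\ \text{ for all }i,\qquad\operatorname{ave}\varphi(z_i)=\mathbb E\varphi(G).\tag{S.3}$$
In particular, $z_i=\psi_\varphi(U_i)$.

*Step 2: The multiplier has small curvature in every direction.* Fix a unit vector $u$ and put $\chi=\partial_u^2\varphi\in\Phi_k$. By Lemma 2(i) and $z\in\mathcal C_k$, the polynomial
$$t\mapsto\mathbb E\varphi\big(G+t\langle u,G\rangle u\big)-\operatorname{ave}\varphi\big(z_i+t\langle u,z_i\rangle u\big)$$
is non-negative on $\mathbb R$. By (S.3) it vanishes at $t=0$, and so its derivative vanishes there. Gaussian integration by parts and (S.3) now give
$$\Lambda\,\mathbb E\chi(G)=\mathbb E\big[\langle u,G\rangle\partial_u\varphi(G)\big]=\operatorname{ave}\big[\langle u,z_i\rangle\langle u,U_i-z_i\rangle\big]\le\tfrac14\operatorname{ave}\langle u,U_i\rangle^2\le K.\tag{S.4}$$

*Step 3: The curvature stays small near the data.* Let $\|w_i\|\le2/k$ for all $i$. The polynomial $\chi$ is convex, has degree at most $2k-2$, and has non-negative homogeneous components. Therefore
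$$\chi(z_i+w_i)\le\Big(1-\frac1k\Big)\chi\Big(\frac{k}{k-1}z_i\Big)+\frac1k\chi(kw_i)\le e^2\chi(z_i)+\frac12\chi(kw_i).$$
We have $\operatorname{ave}\chi(z_i)\le\mathbb E\chi(G)$ because $z\in\mathcal C_k$, and $\chi(kw_i)\le\mathbb E\chi(G)$ by Lemma 2(iii). With (S.4), this yields
$$\operatorname{ave}\chi(z_i+w_i)\le8K/\Lambda.\tag{S.5}$$

*Step 4: Conclusion.* Put $z_i'=\psi_\varphi(U_i')$, so that $\|z_i'-z_i\|\le a\le2/k$. Define
$$H_i=\int_0^1\nabla^2\varphi\big(z_i+r(z_i'-z_i)\big)\,dr\succeq0.$$
Then $U_i-U_i'=(I+H_i)(z_i-z_i')$. Since $(x/(1+x))^2\le x$ for $x\ge0$,
$$\big|\langle u,(U_i-U_i')-(z_i-z_i')\rangle\big|=\big|\langle H_i(I+H_i)^{-1}u,U_i-U_i'\rangle\big|\le a\,(u^\top H_iu)^{1/2}.$$
By (S.5), $\operatorname{ave}u^\top H_iu\le8K/\Lambda<0.03^2$. Averaging over $i$ and taking the supremum over $u$ completes the proof. $\square$

**Proof of Lemma 4.** Put $\Delta=(\mu-\theta)/s$ and $Z_i=(X_i-\mu)/s$. Then $Y_i=Z_i+\Delta$ and $\|\Delta\|\le1/k$. By Lemma 1(i), Lemma 3 applies to the $U_i$. Let $\varphi$ be the polynomial it provides, and set
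$$U_i'=\pi(Y_i-2\Delta),\qquad z_i'=\psi_\varphi(U_i').$$
Both $\|U_i-U_i'\|$ and $\|z_i-z_i'\|$ are at most $2\|\Delta\|$. Condition (A) and $s\ge\sigma$ allow us to use Lemma 1(ii). Combining it with Lemma 3 for $a=2\|\Delta\|$ gives
$$\big\|\Delta-\tfrac12\operatorname{ave}(z_i-z_i')\big\|\le\big(\tfrac{\sqrt3}{2}+0.03\big)\|\Delta\|\le0.9\|\Delta\|.\tag{S.6}$$

We next bound $\operatorname{ave}(z_i+z_i')$ using symmetry. Fix a unit vector $u$, and let
$$f(x)=\big\langle u,\psi_\varphi\big(\pi((x-\theta)/s)\big)\big\rangle.$$
Both maps are odd, and $(2\mu-X_i-\theta)/s=2\Delta-Y_i$. Therefore
$$f(X_i)=\langle u,z_i\rangle,\qquad f(2\mu-X_i)=-\langle u,z_i'\rangle.$$
Let $L=\sqrt{k\Lambda}$. By (3) and $\|z_i-z_i'\|\le1$, both sequences have $2k$th empirical moment at most $(2L)^{2k}$.

Take $\tau=2L\varepsilon^{-1/(2k)}$. Apply (B) to $\operatorname{clip}(f/\tau)\in\mathcal F$, and use $|f-\tau\operatorname{clip}(f/\tau)|\le|f|^{2k}/\tau^{2k-1}$. This gives
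$$|\operatorname{ave}\langle u,z_i+z_i'\rangle|\le5\varepsilon\tau+2\,\frac{(2L)^{2k}}{\tau^{2k-1}}=14L\varepsilon^{1-1/(2k)}.\tag{S.7}$$
Finally,
$$\frac{\mu-\theta^+}{s}=\Delta-\tfrac12\operatorname{ave}(z_i-z_i')-\tfrac12\operatorname{ave}(z_i+z_i'),$$
and the claim follows from (S.6) and (S.7). $\square$

**Proof of Theorem 5.** *Step 1: Uniform convergence.* We use three standard results.

- An existential formula over the reals with $a$ quantified variables, $b$ free variables and $r$ polynomials of degree at most $D\ge2$ has a quantifier-free equivalent. The number and the degrees of its polynomials are at most $(rD)^{O(ab)}$ (Renegar, 1992).
- A family of sets with $p$ real parameters, defined by a fixed Boolean formula in $r$ polynomial conditions of degree at most $D$, has VC dimension at most $2p\log_2(8erD)$ (Goldberg and Jerrum, 1995, Theorem 2.2).
- Over a class of VC dimension $V$, empirical and true probabilities differ by at most $C\sqrt{(V+\log(2/\delta))/n}$, with probability at least $1-\delta/2$ (van der Vaart and Wellner, 1996, Section 2.14).

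Consider the sets $\{x:\langle u,\psi_\varphi(\pi((x-\theta)/s))\rangle\ge c\}$. Write $A_t=M_t+I/d$. A point $x$ belongs to such a set exactly when there exist $y_t\in\mathbb R^d$ and $\nu_t\ge0$ for $t\le d^2$, and $z\in\mathbb R^d$, such that
$$x-\theta=s(y_t+\nu_tA_ty_t),\qquad y_t^\top A_ty_t\le K,\qquad\nu_t(K-y_t^\top A_ty_t)=0,$$
$$d^{-2}\sum_ty_t=z+\nabla\varphi(z),\qquad\langle u,z\rangle\ge c.$$
This formula has $O(d^3)$ quantified variables and polynomials, degree $O(k)$, and $d^{O(k)}$ parameters. The family therefore has VC dimension $d^{O(k)}$. The same holds after all halfspaces and slabs are added.

Both $(X_i^\circ)$ and $(2\mu-X_i^\circ)$ are random samples from $P$. With probability at least $1-\delta$, both empirical measures are within $\varepsilon/4$ of $P$ on this family. We work on that event, which does not depend on the corruption.

By integration over level sets, the average of any $F\in\mathcal F$ over either sample is within $\varepsilon/2$ of $\int F\,dP$. Corruption changes each of the two averages by at most $2\varepsilon$. This proves (B).

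Each slab in (A) has $P$-probability at least $1/2$. It therefore contains at least $(1/2-5\varepsilon/4)n\ge n/3$ data points, which proves (A).

By symmetry, each halfspace $\{x:\langle x-\mu,v\rangle\le\sigma\}$ with $\|v\|=1$ has $P$-probability at least $3/4$. So it contains more than half of the data. Taking $v$ to be plus or minus a coordinate vector gives $\|\theta_0-\mu\|\le\sqrt d\,\sigma=s_0/k$.

*Step 2: Iteration.* Let $\zeta=8\sqrt{k\Lambda}\,\varepsilon^{1-1/(2k)}$ and $e_j=\|\theta_j-\mu\|$. Since $2\le k\le2\log(1/\varepsilon)$, we can choose $\varepsilon_0$ so that $k\zeta\le0.05$. If $e_j\le s_j/k$, Lemma 4 gives
$$e_{j+1}\le0.9e_j+\zeta s_j\le0.95\,s_j/k\le s_{j+1}/k.\tag{S.8}$$
By induction, (S.8) holds for every $j$. For $j\ge\lceil20\log(k\sqrt d)\rceil$ we have $s_j=\sigma$. After $\lceil10\log n\rceil$ further steps,
$$e_J\le\sigma/n+10\zeta\sigma.$$
As $1/n\le\varepsilon$, this is the asserted bound.

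*Step 3: Running time.* There are $O(\log(nkd))$ steps. Each consists of $nd^2$ projections onto ellipsoids, $d^2$ projections onto $\mathcal M$, and one projection onto $\mathcal C_k$.

The set $\mathcal C_k$ contains all configurations with $\max_i\|z_i\|\le\sqrt\Lambda$, by Lemma 2(iii). It is contained in $\{\operatorname{ave}\|z_i\|^2\le\Lambda d\}$. Evaluating $\Gamma$, together with a maximizing polynomial, is a semidefinite program of size $d^{O(k)}$ over the compact set $\mathcal B$. Normalized Gaussian moment tensors give an explicit relative interior point of $\mathcal B$. Thus $\mathcal C_k$ has a polynomial-time weak separation oracle. By the ellipsoid method (Grötschel et al., 1988), all the projections can be computed to accuracy $\eta$ in time polynomial in $n$, $d^k$, $\log(1/\eta)$ and the input length.

It remains to check that finite accuracy is enough. Take $\eta=n^{-C}$, keep the computed matrices $M_t$ in $\mathcal M$, and define $\pi$ using these matrices. The right-hand side of (S.2) increases by at most $\eta d^{O(1)}$. So Lemma 1(i) holds with $4K$ in place of $2K$, which is all that Lemma 3 requires. Lemma 1(ii) and condition (B) hold for arbitrary $M_t\in\mathcal M$.

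The projection onto $\mathcal C_k$ is $1$-Lipschitz, so the computed step differs from the exact step for this $\pi$ by $O(\eta s)$. The factor $8$ in $\zeta$, in place of the factor $7$ in Lemma 4, absorbs this error. $\square$

**Proof of Theorem 6.** Couple the observations with a random sample from $P$ so that the pairs $(X_i,X_i^\circ)$ are independent and $\mathbb P(X_i\ne X_i^\circ)\le\varepsilon$. Let $Z_i=X_i^\circ-\mu$, and let $\Pi$ be the orthogonal projection onto $\operatorname{span}(X_1,\dots,X_m)$. We first show that $\|\mu-\Pi\mu\|\le\sigma\varepsilon$ with high probability. Put
$$\Xi=\sup_{\|u\|\le1}\Big|\sum_{i=1}^m\mathbf 1\{\|Z_i\|\le\rho\}\operatorname{clip}\Big(\frac{\langle u,Z_i\rangle}{\sigma\varepsilon}\Big)\Big|.$$
By symmetry, multiplying the summands by independent random signs does not change the law of $\Xi$. The contraction inequality (Ledoux and Talagrand, 1991, Theorem 4.12) allows us to remove the function $\operatorname{clip}$ at the cost of a factor $2$. Hence $\mathbb E\,\Xi\le2\rho\sqrt m/(\sigma\varepsilon)$, and Markov's inequality gives $\mathbb P(\Xi\ge0.2m)\le0.001$.

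By Chebyshev's inequality, with probability at least $0.999$ at least $0.4m$ of the first $m$ indices satisfy $\|Z_i\|\le\rho$ and at most $0.1m$ are corrupted. Suppose that this happens and that $t=\|\mu-\Pi\mu\|>\sigma\varepsilon$. For $u=(\mu-\Pi\mu)/t$, every uncorrupted $i\le m$ has $\langle u,Z_i\rangle=-t$. Then $\Xi\ge0.4m-2(0.1m)=0.2m$. Consequently, $\|\mu-\Pi\mu\|\le\sigma\varepsilon$ with probability at least $0.998$.

Now condition on the first $m$ pairs. The points $\Pi X_i^\circ$, $i>m$, form a random sample in dimension at most $m$. (If the dimension is below two, append zero coordinates.) Their distribution is centrally symmetric about $\Pi\mu$ and has scale at most $\sigma$. With probability at least $0.999$, at most a fraction $2\varepsilon$ of them is corrupted.

Apply Theorem 5 with $2\varepsilon$ and $\delta=0.001$. Its conditions hold when $\varepsilon_0$ is small and $C$ is large enough. This bounds $\|\widehat\mu-\Pi\mu\|$, and the triangle inequality finishes the proof. Coordinates of the projected points are obtained from the inner products by Gram–Schmidt orthogonalization. $\square$

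**Proof of Corollary 7.** The law of $W+\mu-W'$ is centrally symmetric about $\mu$ and has the same scale and radius as $P_0$. The paired differences form a random sample from a distribution within total variation distance $\varepsilon$ of this law. $\square$

**Proof of Theorem 8.** *Step 1: A one-dimensional construction.* Let $m=2k$, $L=\varepsilon^{-1/m}$ and $b=c\varepsilon L$, where $c\in(0,1/2)$ will be chosen small in terms of $k$. Let $g_a$ be the $N(a,1)$ density, and put $g_\pm=(g_{-b}\pm g_b)/2$. Below, $C_k$ denotes constants depending only on $k$.

For any $y_0,\dots,y_m$ there is a unique polynomial $q$ of degree at most $m$ with $\int_{-1}^1t^jq(t)\,dt=y_j$ for $j\le m$. It satisfies $\sup_{[-1,1]}|q|\le C_k\max_j|y_j|$. It is odd if the $y_j$ with even index vanish, and even if those with odd index vanish.

The even moments of $g_-$ vanish, and its odd moments of order at most $m$ are bounded by $C_kb$. Apply the preceding fact with $y_j=L^{-j}\int x^jg_-(x)\,dx$, and set
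$$o(x)=L^{-1}q(x/L)\,\mathbf 1\{|x|\le L\}.$$
The function $o$ is odd and has the same moments as $g_-$ up to order $m$. Moreover,
$$\eta:=\int|o|\le C_kb/L=C_kc\varepsilon.$$
The moments of $|o|$ up to order $m$ are at most $\eta L^m\le C_kc$. So there is an even function $e$, supported on $[-1,1]$ and bounded by $C_kc$, with the same moments as $|o|$ up to order $m$. Choose $c$ so small that $|e|\le g_+$ and $\eta\le\varepsilon/4$. Define
$$p=\frac{g_+-e}{1-\eta},\qquad A=(1-\eta)p+(|o|+o).$$

Both are probability densities, and $|o|+o$ is non-negative with integral $\eta$. The density $p$ is even, with variance at most $(1+b^2)/(1-\eta)<2$. The density $A$ has the same moments as $g_++g_-=g_{-b}$ up to order $m$.

*Step 2: Hiding the direction.* For a unit vector $v\in\mathbb R^d$, let $P_v$ and $Q_v$ have densities $p(\cdot-b)$ and $A(\cdot-b)$ along $v$, with an independent standard Gaussian component on $v^\perp$. Then $P_v$ is centrally symmetric about $bv$, and $\sigma(P_v)\le2$ by Chebyshev's inequality. Also $Q_v=(1-\eta)P_v+\eta Q'_v$ for some distribution $Q'_v$.

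Let $\gamma=N(0,I_d)$, and let $h_j$ be the orthonormal Hermite polynomials. Because the first $m$ moments of $A(\cdot-b)$ are standard Gaussian,
$$\ell_v:=\frac{dQ_v}{d\gamma}-1=\sum_{j>m}a_jh_j(\langle v,\cdot\rangle).$$
Here $\kappa=\sum_ja_j^2$ does not depend on $d$. It is finite because $A$ is the sum of $g_+$ and a bounded, compactly supported function. In $L^2(\gamma)$,
$$|\langle\ell_v,\ell_w\rangle|=\Big|\sum_{j>m}a_j^2\langle v,w\rangle^j\Big|\le\kappa|\langle v,w\rangle|^{m+1}.$$
Take $v,w$ independent and uniform on the sphere. The operator norm of $\mathbb E_v[\ell_v\otimes\ell_v]$ is at most its Hilbert–Schmidt norm. Hence every query $f$ satisfies
$$\mathbb E_v\langle f,\ell_v\rangle^2\le\big(\mathbb E_{v,w}\langle\ell_v,\ell_w\rangle^2\big)^{1/2}\le C_k\kappa\,d^{-k-1/2}.$$

*Step 3: Conclusion.* Run the algorithm with the answers $\int f\,d\gamma$. Its queries and its output $\theta$ are then independent of $v$. By Markov's inequality and a union bound, all these answers are valid for $Q_v$, except with probability at most
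$$d^{k/3}\cdot d^{2k/3}\cdot C_k\kappa\,d^{-k-1/2}=C_k\kappa\,d^{-1/2}.$$
This is at most $1/6$ for large $d$.

With probability at least $1/2$ we have $\langle\theta,v\rangle\le0$, and then $\|\theta-bv\|\ge b=c\,\varepsilon^{1-1/(2k)}$. Let the oracle return the Gaussian answer whenever that answer is valid. The error is then at least $b$ with probability at least $1/3$ on average over $v$, and hence for some fixed $v$. $\square$
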